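\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Willmore minimizers of odd genus]{On non--orientable Willmore surfaces in $S^3$: minimizers of every odd genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed surface of odd Euler characteristic the Willmore energy of immersions into $S^3$ attains its minimum. The minimizers are inversions of complete minimal surfaces with exactly three embedded planar ends. We construct such surfaces in every odd non--orientable genus by inserting a row of catenoidal necks at a self-tangency of a Boy surface. The same construction yields Willmore surfaces of energy $16\pi$ in every orientable genus. We also determine the energies of all Willmore immersions of $\R P^2$ into $S^3$: they are the numbers $4\pi k$ with $k=3$ or $k\geq5$.
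\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the Willmore energy $W(y)=\int(1+H^2)\,\dd A$ of immersions $y$ of closed non--orientable surfaces into $S^3$. As in the work of Dorfmeister and Wang \cite{DW}, we regard such a surface as a Riemann surface with a free anti-holomorphic involution $\mu$. Their loop group theory describes the critical points of $W$ which are invariant under $\mu$. Here we ask whether $W$ has a minimizer on a given non--orientable surface. This question is raised by Marques and Neves in \cite[Section 4]{MN}; see also Kusner \cite{Ku89}.

On orientable surfaces minimizers exist by Simon \cite{Si} and Bauer--Kuwert \cite{BK}. For non--orientable surfaces in $S^n$, $n\geq4$, there are existence results of Breuning, Hirsch and M\"ader-Baumdicker \cite{BHM} and of Karpukhin, Kusner, McGrath and Stern \cite{KKMS}; see also \cite{BeKe}. These results work below the energy $8\pi$, where all surfaces are embedded. A closed non--orientable surface does not embed into $S^3$, so this approach is not available there. To our knowledge, the only closed non--orientable surface known to carry a minimizer in $S^3$ is $\R P^2$. Its minimizers are the Boy surfaces of energy $12\pi$ found by Bryant \cite{Br88} and Kusner \cite{Ku87}.

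Our main result, Theorem \ref{thm-main}, is the following.

\medskip
{\em Every closed non--orientable surface of odd genus has a real analytic immersion into $S^3$ which minimizes the Willmore energy among all its immersions. The minimal energy is $12\pi$.}
\medskip

Since the minimum does not depend on the genus, nothing prevents a minimizing sequence from losing its handles. Even the set of minimizers is non-compact modulo M\"obius transformations. We therefore construct the minimizers directly, from complete minimal surfaces in $\R^3$ with three planar ends and arbitrarily many handles.

In Section 2 we review planar ends and their description by spinors. In Section 3 we state a gluing theorem: at a suitable self-tangency one can add any number of handles to a minimal surface without creating new ends, and hence without changing the energy of its inversion. In Section 4 we find a Boy surface with such a self-tangency and deduce the main result. A second example gives minimal surfaces with four planar ends in every orientable genus.

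In Section 5 we use the same tools to find all energies of Willmore immersions of $\R P^2$ into $S^3$. Every multiple of $4\pi$ from $12\pi$ on occurs, except for $16\pi$. The proof of the gluing theorem is given in an appendix.

{\em In this paper immersions never have branch points. The genus of a non--orientable surface is its number of cross-caps. We identify $\R^3$ with $\C\times\R$ and $S^2$ with $\C\cup\{\infty\}$, and we put $\mu(z)=-1/\bar z$.}

\section{Review of planar ends and the spinor representation}

The material of this section is due to Bryant \cite{Br84,Br88}, Kusner \cite{Ku87} and Kusner--Schmitt \cite{KS}.

\subsection{Planar ends and the Willmore energy}
A conformal minimal immersion $f$ of a punctured disk has an (embedded) {\em planar end} at $z=0$ if $f=\Re(a/z)+g(z)$, where $0\neq a\in\C^3$, $a\cdot a=0$, and $g$ is harmonic across $0$.

\begin{lemma}\label{lem-energy}
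Let $S$ be a closed surface, and let $f$ be a minimal immersion of $S$ minus $k$ points into $\R^3$ with planar ends at these points. Then $f$ extends to a real analytic Willmore immersion of $S$ into $S^3=\R^3\cup\{\infty\}$ with $W=4\pi k$.
\end{lemma}
\begin{proof}
Near an end, $|z|^2f=\Re(a\bar z)+|z|^2g$ and $|z|^2|f|^2=|a|^2/2+O(|z|)$ are real analytic. So $f/|f|^2$ is a real analytic immersion near $0$. The Willmore equation is M\"obius invariant and extends by continuity. The M\"obius invariance of the Euclidean form $(H^2-K)\dd A$ and the Gauss--Bonnet theorem give $W-2\pi\chi(S)=-\int K_f\,\dd A_f=2\pi(2k-\chi(S))$.
\end{proof}

\begin{lemma}\label{lem-lower}
If $\chi(S)$ is odd, then $W(y)\geq12\pi$ for every immersion $y:S\to S^3$.
\end{lemma}
\begin{proof}
By Banchoff \cite{Ba}, the number of triple points of a generic immersion is congruent to $\chi(S)$ modulo $2$. Approximate $y$ in $C^1$ by generic immersions. These are injective on balls of a fixed radius, so in the limit some point has at least three preimages under $y$. By Li and Yau \cite{LY}, a point with $m$ preimages forces $W\geq4\pi m$.
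\end{proof}

\subsection{Spinors with anti-holomorphic symmetry}
A {\em spinor} on a Riemann surface is a meromorphic section $s(z)\,\dd z^{1/2}$ of a square root of the canonical bundle. A pair $s=(s_1,s_2)^t$ of spinors defines the closed $\C\times\R$--valued form
\begin{equation}\label{eq-omega}
\omega_s=\big(s_1^2\,\dd z+\overline{s_2^2\,\dd z},\ 2\Im(s_1s_2\,\dd z)\big).
\end{equation}
Its primitives are conformal and harmonic, with induced metric $(|s_1|^2+|s_2|^2)^2|\dd z|^2$ and Gauss map $[s]\in\C P^1$. The group $\R_{>0}\times SU(2)$ acts on pairs, and this action corresponds to dilations and rotations of $\R^3$.

We call $s$ {\em admissible} if it has no zeros and if $s=c/z+O(z)$ in a coordinate centered at any of its poles. If $s$ is admissible and $\omega_s$ has no periods, then $f=\int\omega_s$ is a minimal immersion with planar ends at the poles. On $S^2$ there are no periods, and every minimal sphere with planar ends arises in this way.

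On $S^2$, a matrix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL(2,\C)$ acts on spinors by $(s|g)(z)=(cz+d)^{-1}s(gz)$. The map $\mu$ lifts to the antilinear operator
\[
(Js)(z)=z^{-1}\overline{s(\mu(z))},\qquad J^2=-1,\qquad J(z^m)=(-1)^mz^{-m-1}.
\]
We have $J(s|g)=(Js)|g^\mu$ with $g^\mu=(\bar g^{\,t})^{-1}$, and $(Js)(Jt)\,\dd z=\overline{\mu^*(st\,\dd z)}$. We call a pair {\em real} if $s_2=Js_1$. Then $\mu^*\omega_s=\omega_s$, and $s_1,s_2$ are linearly independent unless both vanish. Conversely, $\mu^*\omega_s=\omega_s$ implies $s_2=\pm Js_1$, and the sign is changed by a reflection of $\R^3$.

A global primitive $f$ of a $\mu$--invariant form is itself $\mu$--invariant, because the constant $f\circ\mu-f$ changes sign under $\mu$. Hence real admissible pairs describe the minimal projective planes with planar ends.

\subsection{The skew form}\label{sec-skew}
Fix points $p_1,\dots,p_n$ on a compact Riemann surface. For a spinor with at most simple poles at these points, and no others, write $s=c_\alpha(s)/z+b_\alpha(s)+O(z)$ at $p_\alpha$. Following \cite{KS}, put
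\[
\Omega(s,t)=\sum_\alpha c_\alpha(s)\,b_\alpha(t).
\]
Each summand is independent of the coordinate. The residue theorem for $st\,\dd z$ shows that $\Omega$ is skew.

On $S^2$ these spinors form an $n$--dimensional space $\V$, on which the residues $c_\alpha$ are coordinates. So $t\in\ker\Omega$ if and only if all constant terms $b_\alpha(t)$ vanish. If all $p_\alpha$ are finite, then $s=\sum c_\alpha(s)/(z-p_\alpha)$ and
\begin{equation}\label{eq-skew}
\Omega(s,t)=\sum_{\alpha\neq\beta}\frac{c_\alpha(s)c_\beta(t)}{p_\alpha-p_\beta}.
\end{equation}
If the set of points is $\mu$--invariant, then $J$ preserves $\V$ and $\Omega(Js,Jt)=\overline{\Omega(s,t)}$. In particular $\Omega(s,Js)$ is real.

\subsection{Inversion of null curves}\label{sec-inv}
Let $s$ be a real pair on $S^2$ such that $ss^t\dd z$ has no residues. Then $ss^t\dd z=\dd M$ for a rational matrix $M=\left(\begin{smallmatrix}A&B\\B&C\end{smallmatrix}\right)$, and $f=(A+\bar C,2\Im B)$. We choose the constants of integration such that $A\circ\mu=\bar C$ and $B\circ\mu=-\bar B$. This determines $M$ up to adding a matrix
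\[
V=\begin{pmatrix}v&ib\\ ib&\bar v\end{pmatrix},\qquad (v,b)\in\C\times\R.
\]
We identify $V$ with the point $(v,b)\in\R^3$, so that $\det V=|V|^2$. If $\Delta=\det M\not\equiv0$, put
\begin{equation}\label{eq-inv}
\tilde M=-M^{-1},\qquad \tilde s=M^{-1}s=\Delta^{-1}(Cs_1-Bs_2,\ As_2-Bs_1)^t.
\end{equation}
Then $\dd\tilde M=\tilde s\tilde s^t\dd z$, the pair $\tilde s$ is real, and $\tilde M$ has the same symmetry as $M$.

\section{Adding handles at a self-tangency}

We treat two types of admissible pairs on $S^2$ simultaneously.
\begin{enumerate}
\item[(P)] Real pairs with six poles, giving projective planes with three ends. Here we put $\K=\R$.
\item[(S)] Arbitrary pairs with four poles, giving spheres with four ends. Here we put $\K=\C$.
\end{enumerate}

\subsection{The gluing theorem}

\begin{definition}\label{def-tan}
Let $s^\theta$ be a smooth one-parameter family of admissible pairs of type {\rm(P)} or {\rm(S)}, with minimal immersions $f_\theta$. Let $p\neq q$ be points which are not poles of $s^{\theta_0}$, with $q\neq\mu(p)$ in case {\rm(P)}. We say that $p,q$ form a {\em regular self-tangency} at $\theta_0$ if:
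\begin{enumerate}
\item $f_{\theta_0}(p)=f_{\theta_0}(q)$, and the unit normals at $p$ and $q$ are opposite;
\item the vector valued second fundamental forms at $p$ and $q$ are different;
\item $\frac{\dd}{\dd\theta}\big|_{\theta_0}(f_\theta(p)-f_\theta(q))$ is transversal to the common tangent plane.
\end{enumerate}
\end{definition}

In case (P), equal normals become opposite when $q$ is replaced by $\mu(q)$.

\begin{theorem}\label{thm-glue}
Assume that a family of type {\rm(P)} has a regular self-tangency. Then for every $N\geq1$ there is a complete minimal immersion into $\R^3$ of the non--orientable surface of genus $2N+1$ minus three points, with three planar ends.

If a family of type {\rm(S)} has a regular self-tangency, then the same holds for the orientable surface of genus $N$ with four planar ends.

In both cases infinitely many conformal types occur for each $N$.
\end{theorem}

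The proof is given in Appendix A. The only global information it needs is Lemma \ref{lem-par} below.

\subsection{Moving the ends}\label{sec-par}
Write $s^0=s^{\theta_0}$. Number the poles so that $p_2=\mu(p_1)$ in case (P). Let $\V'\subset\V$ consist of the spinors which are regular at $p_1$ and $p_2$.

The form $\Omega$ is non-degenerate on $\V'$. In case (S) this is clear from \eqref{eq-skew}. In case (P) its Pfaffian is $1/a+1/b+1/c$, where $a=p_{34}p_{56}$, $b=-p_{35}p_{46}$, $c=p_{36}p_{45}$ and $p_{\alpha\beta}=p_\alpha-p_\beta$. Since $a+b+c=0$, it vanishes only if $a^2+ab+b^2=0$. But two antipodal pairs lie on a circle, so the cross ratio $a/b$ is real.

By condition (2) the surface is not a plane, so $s^0_1,s^0_2$ are independent elements of $\ker\Omega$. Hence they span a complement of $\V'$ in $\V$.

Let $\mathcal A$ be the manifold whose points consist of the positions of the poles and the residues of a pair at $p_1,p_2$. In case (P) we impose the reality conditions on these data. Let $a_0\in\mathcal A$ correspond to $s^0$. For $a$ near $a_0$ there is a unique pair $t^a\in\V^2$ with the prescribed residues and with $\Omega(\V',t^a_1)=\Omega(\V',t^a_2)=0$. It depends smoothly on $a$, and it is real in case (P). The pairs $s^\theta$ are of this form.

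Fix a path $\gamma$ from $p$ to $q$ which avoids the poles, and let $\nu$ be the unit normal of $f_{\theta_0}$ at $p$. Put
\[
\lambda(a)=\Omega(t^a_1,t^a_2)\in\K,\qquad \delta(a)=-\Big\langle\int_\gamma\omega_{t^a},\nu\Big\rangle\in\R.
\]
Both functions vanish at $a_0$.

\begin{lemma}\label{lem-par}
The map $(\lambda,\delta)$ into $\K\times\R$ is a submersion at $a_0$.
\end{lemma}
\begin{proof}
After a rotation of $S^2$ all poles are finite. Write $s^0_i=c_{i\alpha}/(z-p_\alpha)+d_{i\alpha}(z-p_\alpha)+\cdots$. Since $s^0_i\in\ker\Omega$, the variation of the residues does not contribute to the derivative of \eqref{eq-skew}. Therefore
\[
\dd\lambda=\sum_\alpha(c_{1\alpha}d_{2\alpha}-c_{2\alpha}d_{1\alpha})\,\dd p_\alpha\qquad\hbox{at }a_0.
\]
The Wronskian $s^0_1(s^0_2)'-s^0_2(s^0_1)'$ has at most simple poles, and its residue at $p_\alpha$ is twice the coefficient of $\dd p_\alpha$. It is a non-zero quadratic differential on $S^2$, so it has a pole. Thus some coefficient is non-zero.

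In case (S) this shows that $\dd\lambda$ maps onto $\C$. In case (P) the antipode of $p_\alpha$ contributes a multiple of $\dd\bar p_\alpha$, so again $\dd\lambda\neq0$. Finally, $\lambda$ vanishes along the family $s^\theta$, while $\delta$ has non-zero derivative along it by condition (3).
\end{proof}

\begin{remark}
The construction of minimal surfaces by opening nodes at a balanced configuration of points is due to Traizet \cite{Tr}. Our necks lie at the rescaled zeros of a Hermite polynomial. This is the equilibrium configuration of Stieltjes, which Traizet and Weber \cite{TW} used for gluing helicoids.
\end{remark}

\section{Willmore minimizers of odd genus}

\subsection{A self-tangent Boy surface}
We start from the minimal M\"obius strip of Meeks \cite{Me}, given by the real pair $\sigma=(z^{-2}+z^{-1},\ z-1)^t$. For $0\neq v\in\C$, a primitive $M$ of $\sigma\sigma^t\dd z$ as in Section \ref{sec-inv} has the entries
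\[
A=v-\tfrac13z^{-3}-z^{-2}-z^{-1},\qquad B=z+z^{-1},\qquad C=\bar v+\tfrac13z^3-z^2+z.
\]
The inversion \eqref{eq-inv} gives the real pair $s=M^{-1}\sigma$ and the minimal surface
\begin{equation}\label{eq-boy}
f=\big(-C/\Delta-\overline{A/\Delta},\ 2\Im(B/\Delta)\big).
\end{equation}
We put $v=1/(3r^3)$ and $r=\varepsilon e^{-i\theta}$.

\begin{proposition}\label{prop-boy}
For every small $\varepsilon>0$, the pairs $s$, $\theta\in\R$, form a family of admissible pairs of type {\rm(P)}. This family has a regular self-tangency.
\end{proposition}
\begin{proof}
Substitute $z=rw$. Locally uniformly in $w\neq0$,
\begin{gather*}
A=v\big(1-w^{-3}+O(\varepsilon)\big),\qquad B=r^{-1}\big(w^{-1}+O(\varepsilon)\big),\qquad C=\bar v\big(1+O(\varepsilon)\big),\\
\Delta=|v|^2\big(1-w^{-3}+O(\varepsilon)\big).
\end{gather*}
The error terms are real analytic in $(w,\varepsilon,\theta)$ up to $\varepsilon=0$.

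The function $\Delta$ has triple poles at $0$ and $\infty$, hence six zeros. Three of them are simple zeros near $w^3=1$, and the others are their antipodes. At these points $M^{-1}$ has a simple pole. So $ss^t$ has a double pole without residue, which means that $s$ has a simple pole without constant term. At the other points of $\C\setminus\{0\}$ the pair $s$ is finite and non-zero, since $\sigma$ is. Moreover $s(0)=(0,2/\bar v)^t$, and the point $\infty$ is covered by symmetry. Thus $s$ is admissible of type (P).

Multiply the horizontal component of \eqref{eq-boy} by $-v$ and the vertical component by $\varepsilon|v|^2/2$. For $w\neq0$ and $w^3\neq1$ the result is
\[
F=\Big(1+\frac{w^3}{w^3-1},\ \Im\big(e^{i\theta}G(w)\big)\Big)+O(\varepsilon),\qquad G(w)=\frac{w^2}{w^3-1}.
\]
Let $w_\pm=2^{1/3}e^{\pm i\pi/3}$, so that $w_\pm^3=-2$. Near $w_+$ and $w_-$ the map $F$ parametrizes two graphs over a common horizontal disk. For $\varepsilon=0$, in the coordinate $w$ near $w_+$, the difference of their heights is
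\[
\Im\big(e^{i\theta}(1-e^{-4\pi i/3})\,G(w)\big).
\]
Since $G'=-w(w^3+2)/(w^3-1)^2$ has a simple zero at $w_+$, this function has a non-degenerate critical point there. The critical value is $-2^{2/3}3^{-1/2}\cos\theta$, which has a simple zero at $\theta=\pi/2$.

By the implicit function theorem, for small $\varepsilon>0$ the difference of heights still has a non-degenerate critical point, and the critical value has a simple zero at some $\theta_0$. So the two sheets of $F$ are tangent for $\theta=\theta_0$, they have different second fundamental forms there, and they separate with non-zero normal speed as $\theta$ varies. These three properties are preserved by invertible linear maps depending smoothly on $\theta$. Hence they hold for $f$. The two points are close to $z=0$, so they are not antipodal. Replacing one of them by its antipode if necessary, we obtain a regular self-tangency.
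\end{proof}

\subsection{The minimizers}

\begin{theorem}\label{thm-main}
Let $S$ be a closed non--orientable surface of odd genus $h$.
\begin{enumerate}
\item There is a complete minimal immersion of $S$ minus three points into $\R^3$ with three planar ends.
\item The Willmore energy of immersions $S\to S^3$ attains its minimum $12\pi$ at a real analytic immersion.
\item If $h\geq3$, there are minimizers in infinitely many conformal classes.
\end{enumerate}
\end{theorem}
\begin{proof}
For $h=1$, part (1) is contained in Proposition \ref{prop-boy}. For $h=2N+1\geq3$ it follows from Proposition \ref{prop-boy} and Theorem \ref{thm-glue}. By Lemma \ref{lem-energy} these surfaces extend to real analytic immersions $S\to S^3$ with $W=12\pi$. They are minimizers by Lemma \ref{lem-lower}. Part (3) is the last statement of Theorem \ref{thm-glue}.
\end{proof}

\subsection{Orientable examples}

\begin{theorem}\label{thm-16}
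In every orientable genus there is a complete minimal surface in $\R^3$ with exactly four ends, all of them planar. Hence every closed orientable surface has a Willmore immersion into $S^3$ with $W=16\pi$.
\end{theorem}
\begin{proof}
We use the associated family of one of Kusner's spheres \cite{Ku87}. Let $R=z^4+2\sqrt3z^2-1$ and
\[
s^\theta=e^{i\theta/2}R^{-1}\big(\sqrt3z^2+1,\ z^3-\sqrt3z\big)^t.
\]
For $\theta=0$, primitives of $s_1^2$, $s_1s_2$, $s_2^2$ are
\[
A=-\frac zR,\qquad B=\frac{1-\sqrt3z^2}{2R},\qquad C=-\frac{z^3}R.
\]
The pair has no zeros on $S^2$, so it is admissible of type (S). For $f_\theta=(e^{i\theta}A+\overline{e^{i\theta}C},\,2\Im(e^{i\theta}B))$ we find $f_\theta(0)=(0,-\sin\theta)$ and $f_\theta(\infty)=0$. For $\theta=0$ the normals at $0$ and $\infty$ are vertical and opposite. To second order, the two sheets are the graphs of $-\sqrt3\Im w^2$ and $\sqrt3\Im w^2$ over the horizontal coordinate $w$. So $0,\infty$ form a regular self-tangency, and Theorem \ref{thm-glue} and Lemma \ref{lem-energy} apply.
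\end{proof}

\begin{remark}\
\begin{enumerate}
\item The case $h=1$ of Theorem \ref{thm-main} is the result of Bryant and Kusner, and the surfaces \eqref{eq-boy} belong to the family described in \cite{Br88,KS}. Minimal tori with four planar ends are also known, see \cite{KS}.
\item Theorem \ref{thm-main} concerns the minimum over all immersions. We do not claim that it is attained in each regular homotopy class, and we do not treat even genus.
\end{enumerate}
\end{remark}

\section{The energies of Willmore immersions from $\R P^2$ into $S^3$}

By Bryant \cite{Br84}, every Willmore sphere in $S^3$ becomes a minimal surface with planar ends under a suitable stereographic projection. Passing to the double cover, we see that the same holds for $\R P^2$. So $W=4\pi k$, where $k$ is the number of ends, and $k\geq3$ by Lemma \ref{lem-lower}. Kusner \cite{Ku87} gave examples for all odd $k\geq3$. We have not found the even values treated in the literature.

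\begin{theorem}\label{thm-rp2}
There is a Willmore immersion $\R P^2\to S^3$ with $W=4\pi k$ if and only if $k=3$ or $k\geq5$.
\end{theorem}

\subsection{Existence for $k=3$ and $k\geq5$}
Let $\mathcal C$ be the space of configurations of $k$ distinct points of $\R P^2$. It is a connected manifold of dimension $2k$. Represent the points by unit vectors $u_\alpha\in\C^2$, and put $u_{k+\alpha}=ju_\alpha$, where $j(a,b)=(-\bar b,\bar a)$. In homogeneous coordinates $\Omega$ has the skew matrix $(1/\det(u_\alpha,u_\beta))$. Its Pfaffian $D$ does not depend on the choices. It is real, since conjugation amounts to the substitution $(u,ju)\mapsto(ju,-u)$. So $D$ is a real analytic function on $\mathcal C$ with a semialgebraic zero set. It vanishes exactly when $\ker\Omega$ contains a non-zero real pair.

\medskip
{\em The function $D$ changes sign.} Let $n=k$ if $k$ is odd, and $n=k-1$ if $k$ is even. For $\tau>0$ put $w_1=\tau$ and $w_2=-1/\tau$. Consider the configuration formed by the roots of $z^n=w_1$ and $z^n=w_2$, together with $0,\infty$ if $k$ is even.

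The linear map from $\V$ to the constant terms has determinant $D^2$, up to a nowhere vanishing analytic factor. It splits according to the characters of $\mathbb Z_n$. For $0\leq m<n$, the spinor $z^m\big(C_1/(z^n-w_1)+C_2/(z^n-w_2)\big)$ has the constant term
\[
z_0^m\Big(\frac{\beta_mC_1}{w_1}+\frac{C_2}{w_1-w_2}\Big),\qquad\beta_m=\frac{2m+1-n}{2n},
\]
at a root $z_0$ of $z^n=w_1$, and symmetrically for $w_2$. So the $m$-th block has determinant $(\tau+\tau^{-1})^{-2}-\beta_m^2$.

If $k$ is even, only the blocks $m=0$ and $m=n-1$ change. The first acquires the spinor $1$ and the constant term at $0$. Its determinant becomes $(\tau+\tau^{-1})^{-2}-\big(\frac{n+1}{2n}\big)^2<0$. The second is conjugate to the first under $J$.

Take $m=0$ for odd $k$, and $m=1$ for even $k\geq6$. Then $0<|\beta_m|<1/2$. Where $\tau+\tau^{-1}=1/|\beta_m|$, exactly the two blocks $m$ and $n-1-m$ are singular, and their determinants have simple zeros. So $D$ has a simple zero along our path. Therefore the set $\{D=0\}$ disconnects $\mathcal C$, and it has dimension at least $2k-1$.

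\medskip
{\em Most zeros of $D$ give immersions with $k$ ends.} Let $s\neq0$ be a real pair in $\ker\Omega$. If $s$ is regular at a marked point, then it vanishes there. So it suffices to show that the configurations for which such an $s$ has a zero form a set of dimension at most $2k-2$.

Let $R$ be a binary form of degree $2k'\leq2k$ vanishing at the poles of $s$. The functions $1,A,B,C,\Delta$ of Section \ref{sec-inv} have at most simple poles, so $X=R\cdot\operatorname{span}(1,A,B,C,\Delta)$ is a space of binary forms of degree $2k'$. The Wronskian of these five functions is $4(s_1s_2'-s_2s_1')^5$. To check this, use $z=s_2/s_1$ as a local coordinate. Then $\Delta'=s_1^2(C-2Bz+Az^2)$, and the third derivative of the bracket is $2s_1^2$.

Thus $\dim X=5$, and the Wronskian of $X$ is a constant multiple of $\varrho^5$, where $\varrho=R(s_1s_2'-s_2s_1')$. The divisor of $\varrho$ is $\mu$--invariant of degree $2k'-4$, and it has a multiple point at each zero of $s$. So it depends on at most $2k'-6$ real parameters. The Wronski map on the Grassmannian of subspaces of binary forms is finite \cite{EH}. Hence each such divisor allows only finitely many $X$. The $\mu$--invariant divisors in $X$ depend on at most four real parameters, and the remaining marked points are zeros of $\varrho$. The total dimension is at most $2k'-2\leq2k-2$, as required.

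\subsection{Non-existence for $k=4$}
Let $s$ be a real admissible pair with eight poles, and let $M$ and $R$ be as above. The binary octic $P_V=R\det(M-V)/(1+|V|^2)$ depends continuously on $V\in S^3=\R^3\cup\{\infty\}$, and $P_\infty=R$.

For fixed $z$, the set of $V$ with $P_V(z)=0$ is a circle or a point. Indeed, if $M(z)=V_1+iV_2$ with $V_1,V_2\in\R^3$, it is given by $|V-V_1|=|V_2|$ and $V-V_1\perp V_2$. At a pole it is a line together with $\infty$. So the compact set $\{(z,V):P_V(z)=0\}$ is connected. It cannot be an eight-sheeted covering of $S^3$. Hence some $P_V$ has a multiple root, which we rotate to $z=0$.

We may assume that $0$ is not a pole. Otherwise we replace $M$ by $-(M-V')^{-1}$ for a generic large $V'$. By \eqref{eq-inv} the new pair is finite and non-zero at the old poles, so it is again admissible. Its poles are the roots of $P_{V'}$, and the family of divisors of the $P_V$ is only reparametrized. Then $V\neq\infty$, and we absorb $V$ into $M$.

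Let $\Pi$ be the span of the components of $\tilde s=M^{-1}s$. It is $J$--invariant, and products of its elements have no residues. Its poles lie at the roots of $R\Delta$, and they are at most simple at the simple roots.

To study $\Pi$ at $0$, choose a complex basis of $\C^2$ and a local coordinate in which $s=(1,g)^t$, where $g$ vanishes to order $m\geq1$. From $\Delta(0)=\Delta'(0)=0$ we get $B(0)=C(0)=0$. Write $A=c+z$. Then $\Delta$ vanishes to order $2m+1$ if $c\neq0$, and to order $2m+2$ if $c=0$. In particular $\Delta\not\equiv0$. The order at $\infty$ is the same and $R\Delta$ has degree $8$, so $m=1$. By \eqref{eq-inv}, the two components of $\tilde s$ have the orders $(0,-2)$ if $c\neq0$, and $(-1,-2)$ if $c=0$.

We return to the standard coordinate $z$. If $c=0$, the only poles are $0$ and $\infty$. An element $t\in\Pi$ with a simple pole at $0$ has no constant term there, so $t=z^{-1}+ez$ after scaling. But then $t\cdot Jt$ has the residue $-1-|e|^2\neq0$.

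If $c\neq0$, there are two more poles. After a rotation they are $a$ and $-1/a$ with $0<a\leq1$. Since products have no residue at $0$, there is a number $\vartheta\in\C$ such that the Laurent coefficients at $0$ of every element of $\Pi$ satisfy
\begin{equation}\label{eq-theta}
c_{-1}=\vartheta c_{-2},\qquad c_1=-\vartheta c_0.
\end{equation}
Let $0\neq t\in\Pi$ be regular at $\infty$. Then $Jt$ is regular at $0$, so $t$ has a double pole at $0$. After scaling,
\[
t=z^{-2}+\vartheta z^{-1}+\frac P{z-a}+\frac Q{1+az},\qquad
Jt=z-\bar\vartheta+\frac{\bar Q}{z-a}-\frac{\bar P}{1+az}.
\]
Put $\alpha=a^{-2}(1+a\vartheta)$ and $\beta=a-\vartheta$. The constant terms of $t$ and $Jt$ at $a$ vanish, so $Q=-(1+a^2)\alpha$ and $P=(1+a^2)\beta$. The second equation of \eqref{eq-theta} for $Jt$ now gives
\[
|\vartheta|^2-1=(1+a^2)(|\alpha|^2+|\beta|^2)\geq|1+a\vartheta|^2+|a-\vartheta|^2=(1+a^2)(1+|\vartheta|^2).
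\]
This is impossible, and Theorem \ref{thm-rp2} is proved. \qed

\section{Appendix A: Proof of Theorem \ref{thm-glue}}

We keep the notation of Section \ref{sec-par}. In case (S), everything which refers to $\mu$ or $J$ is to be omitted. Let $e_1,e_2$ be the standard basis of $\C^2$.

\subsection{The necks}
By condition (2) of Definition \ref{def-tan}, the difference of the heights of the two sheets begins with a non-zero harmonic quadratic form. After a similarity we may therefore assume that $\nu=(0,1)\in\C\times\R$, and that the height of the sheet at $p$ minus that of the sheet at $q$ is $-2\Re w^2+O(|w|^3)$.

Choose M\"obius coordinates $x$ centered at $p$ and $y$ centered at $q$, together with lifts to $SL(2,\C)$, such that
\[
s^0(x)=\big(1+O(x),\ \kappa_1x+O(x^2)\big)^t,\qquad s^0(y)=\big(\kappa_2y+O(y^2),\ 1+O(y)\big)^t.
\]
By \eqref{eq-omega}, the sheets are $(x,\Im\kappa_1x^2)$ and $(\bar y,\Im\kappa_2y^2)$ to leading order. Hence
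\begin{equation}\label{eq-kappa}
\kappa_1+\bar\kappa_2=-2i.
\end{equation}

Fix $r_0>0$ so small that the disks $|x|\leq2r_0$, $|y|\leq2r_0$ and their $\mu$--images are disjoint and free of poles. We also require $|s^0_1|\geq1/2$ on the first disk and $|s^0_2|\geq1/2$ on the second. We choose the path $\gamma$ so that it begins with the segment from $x=0$ to $x=ir_0$, ends with the segment from $y=-ir_0$ to $y=0$, and otherwise avoids $p,q,\mu(p),\mu(q)$.

The zeros $h_1,\dots,h_N$ of the Hermite polynomial $H_N$ are real and distinct. The equation $H_N''-2xH_N'+2NH_N=0$ gives
\begin{equation}\label{eq-hermite}
h_j=\sum_{l\neq j}\frac1{h_j-h_l}.
\end{equation}
Our unknown is $Z=(\ell,\xi,\zeta,r)\in\K\times\C^N\times\C^N\times\C^N$. It ranges over a small closed ball $\mathcal B$ around the point $Z_0$ given by $\ell=0$, $\xi_j=\zeta_j=h_j$, $r_j=1$. For small $\eta>0$ put
\[
L=\log(1/\eta),\qquad x_j=\eta\xi_j,\qquad y_j=\eta\zeta_j,\qquad\rho_j=\eta^2r_j.
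\]
By Lemma \ref{lem-par}, $(\lambda,\delta)$ has a smooth local section through $a_0$. We use it to choose $a\in\mathcal A$ with
\begin{equation}\label{eq-a}
\lambda(a)=\eta^2L\,\ell,\qquad\delta(a)=4(N+1)\eta^2L,\qquad a=a_0+O(\eta^2L).
\end{equation}
All estimates below are uniform in $Z\in\mathcal B$, and all constructions are continuous in $Z$. The constants may depend on $N$.

Let $\mathcal D$ consist of the disks $D_j=\{|x-x_j|<|\rho_j|\}$ and $D_j^*=\{|y-y_j|<|\rho_j|\}$, together with their $\mu$--images. The relation $(x-x_j)(y-y_j)=\rho_j^2$ maps the exterior of $D_j$ onto $D_j^*$. We lift it to $g_j\in SL(2,\C)$ by
\begin{equation}\label{eq-g}
\begin{split}
(\varphi|g_j)(x)&=\frac{i\rho_j}{x-x_j}\,\varphi\Big(y_j+\frac{\rho_j^2}{x-x_j}\Big),\\
(\varphi|g_j^{-1})(y)&=\frac{-i\rho_j}{y-y_j}\,\varphi\Big(x_j+\frac{\rho_j^2}{y-y_j}\Big).
\end{split}
\end{equation}
The disks $\mu(D_j)$ and $\mu(D_j^*)$ are paired by $g_j^\mu$. Thus each $D\in\mathcal D$ has a partner $D^*$ and a matrix $g_D$ which maps the exterior of $D$ onto $D^*$, with $g_{D^*}=g_D^{-1}$.

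Remove all these disks from $S^2$ and identify the boundary circles by the maps $g_D$. This gives a compact Riemann surface $\Sigma$, and the matrices $g_D$ define a spin bundle on it. In case (S), $\Sigma$ has genus $N$. In case (P) it has genus $2N$, and $\mu$ descends to a free anti-holomorphic involution. Then $\Sigma/\mu$ is the non--orientable surface of genus $2N+1$.

\subsection{Spinors on $\Sigma$}
Let $\hat D$ be the disk of radius $c\eta$ concentric with $D$. Near $\mu(p)$ and $\mu(q)$ we use the coordinates transported by $\mu$. The constant $c>0$ is chosen so that these disks are disjoint. Given $t\in\V$, consider the linear system
\begin{equation}\label{eq-system}
\varphi_D=t+\sum_{E\in\mathcal D,\ E\neq D}\varphi_{E^*}|g_E\quad\hbox{on }\hat D,\qquad D\in\mathcal D,
\end{equation}
for bounded holomorphic spinors $\varphi_D$ on $\hat D$. By \eqref{eq-g}, in the supremum norm a term of the sum is $O(\eta)\|\varphi_{E^*}\|$ if $E$ and $D$ lie near the same one of the points $p,q,\mu(p),\mu(q)$. Otherwise it is $O(\eta^2)\|\varphi_{E^*}\|$. So for small $\eta$ the Neumann series gives a unique solution, and $\varphi_D=t+O(\eta)$.

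Outside the disks put
\[
\Theta t=t+\sum_{E\in\mathcal D}\varphi_{E^*}|g_E.
\]
Near $\partial D$ this equals $\varphi_D+\varphi_{D^*}|g_D$, and near $\partial D^*$ it equals $\varphi_{D^*}+\varphi_D|g_D^{-1}$. Hence $(\Theta t)|g_D=\Theta t$ near $\partial D$, and $\Theta t$ is a spinor on $\Sigma$. It has the same poles and residues as $t$. At a fixed distance from $p,q,\mu(p),\mu(q)$ we have $\Theta t-t=O(\eta^2)$. By uniqueness, $\Theta$ commutes with $J$.

\subsection{The ends}
The form $\Omega_\eta(t,t')=\Omega(\Theta t,\Theta t')$ on $\V$ is skew, by the residue theorem on $\Sigma$. Moreover $\Omega_\eta=\Omega+O(\eta^2)$, so it is non-degenerate on $\V'$.

Let $t=(t_1,t_2)^t\in\V^2$ be the unique pair which has the same residues as $t^a$ at $p_1,p_2$ and satisfies $\Omega_\eta(\V',t_i)=0$. Then $t=t^a+O(\eta^2)$. We define $s=\Theta t$. In case (P) the pairs $t$ and $s$ are real by uniqueness, so $\mu^*\omega_s=\omega_s$. By \eqref{eq-a},
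\begin{equation}\label{eq-E1}
\Omega_\eta(t_1,t_2)=\eta^2L\big(\ell+o(1)\big)\in\K.
\end{equation}
If this number vanishes, then $t_1,t_2\in\ker\Omega_\eta$, because they span a complement of $\V'$. In that case all constant terms of $s$ at its poles vanish.

\subsection{The periods}
From now on $\varphi_D$ denotes the pair solving \eqref{eq-system} for this $t$. Near $p$ and $q$ we have $t=s^0+O(\eta^2L)$. Hence $\varphi_{D_j}=e_1+O(\eta)$ and $\varphi_{D_j^*}=e_2+O(\eta)$. Outside the disks, for $|x|\leq2r_0$ and $|y|\leq2r_0$ respectively, this gives
\begin{equation}\label{eq-s}
\begin{split}
s(x)&=t(x)+\sum_l\frac{i\rho_l}{x-x_l}\big(e_2+O(\eta)\big)+O(\eta^2),\\
s(y)&=t(y)-\sum_l\frac{i\rho_l}{y-y_l}\big(e_1+O(\eta)\big)+O(\eta^2).
\end{split}
\end{equation}
Similarly, \eqref{eq-system} shows that
\[
\varphi_{D_j}(x_j)=\big(1+O(\eta),\ \eta U_j+o(\eta)\big)^t,\qquad
\varphi_{D^*_j}(y_j)=\big(\eta V_j+o(\eta),\ 1+O(\eta)\big)^t,
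\]
where
\[
U_j=\kappa_1\xi_j+i\sum_{l\neq j}\frac{r_l}{\xi_j-\xi_l},\qquad
V_j=\kappa_2\zeta_j-i\sum_{l\neq j}\frac{r_l}{\zeta_j-\zeta_l}.
\]

{\em Periods around the necks.} On $\partial D_j$ we have $s=\varphi_{D_j}+\varphi_{D_j^*}|g_j$. The first summand is holomorphic inside the circle. The second is holomorphic outside and is $O(1/x)$. So only the mixed terms contribute to $\oint ss^t\dd x$. Let $u_n$ and $v_n$ be the Taylor coefficients of $\varphi_{D_j}$ at $x_j$ and of $\varphi_{D^*_j}$ at $y_j$. Then
\[
\oint_{\partial D_j}ss^t\dd x=-2\pi\rho_j\sum_{n\geq0}\rho_j^{2n}(u_nv_n^t+v_nu_n^t).
\]
For $n\geq1$, Cauchy's estimate gives $|u_n|,|v_n|\leq C\eta(c\eta)^{-n}$. So the terms with $n\geq1$ contribute $O(\eta^4)$ to the sum. By \eqref{eq-omega},
\begin{equation}\label{eq-E2}
\oint_{\partial D_j}\omega_s=-4\pi\Big(\eta^3\big(r_jV_j+\overline{r_jU_j}+o(1)\big),\ \eta^2\big(\Im r_j+o(1)\big)\Big).
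\end{equation}

{\em Periods through the necks.} Define a loop $b_j$ on $\Sigma$ as follows. It runs vertically from $x=x_j+i|\rho_j|$ to $x=x_j+ir_0$, and then straight to $x=ir_0$. It follows $\gamma$ to $y=-ir_0$, runs straight to $y=y_j-ir_0$, and then vertically to $y=y_j-i|\rho_j|$. A short arc of $\partial D_j^*$ closes it up. This arc contributes $O(\eta^2)$, since $s$ is bounded there.

On the first segment write $x=x_j+iu$. Since the $\xi_l$ are close to distinct real numbers, $|x-x_l|\geq u/2$ for all $l$, and the segment avoids the other disks. Also $t=e_1+O(\eta+u)$. Hence \eqref{eq-s} gives
\[
ss^t=tt^t+\sum_l\frac{i\rho_l}{x-x_l}(e_1e_2^t+e_2e_1^t)+O\Big(\eta^2+\frac{\eta^3}u+\frac{\eta^4}{u^2}\Big).
\]
The error term integrates to $O(\eta^2)$. The integral of $\dd x/(x-x_l)$ is $2L+O(1)$ for $l=j$, and $L+O(1)$ otherwise. The vertical segment near $q$ gives the same logarithmic contribution, because both the sign in \eqref{eq-s} and the direction (towards the neck) are reversed. On the remaining parts $s=t+O(\eta^2)$.

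Moreover, $\int_{b_j}tt^t\dd z$ equals $\int_\gamma t^a(t^a)^t\dd z-x_je_1e_1^t+y_je_2e_2^t+O(\eta^2)$. Altogether,
\[
\int_{b_j}\omega_s=\int_\gamma\omega_{t^a}+\Big(\bar y_j-x_j,\ 4\eta^2L\,\Re\big(r_j+\textstyle\sum_lr_l\big)\Big)+O(\eta^2).
\]
By \eqref{eq-a}, the first term on the right is $\big(O(\eta^2L),\,-4(N+1)\eta^2L\big)$. Therefore
\begin{equation}\label{eq-E3}
\int_{b_j}\omega_s=\Big(\eta\big(\bar\zeta_j-\xi_j+o(1)\big),\ 4\eta^2L\big(\Re(r_j+\textstyle\sum_lr_l)-N-1+o(1)\big)\Big).
\end{equation}

\subsection{Solving the equations}
Divide the components of \eqref{eq-E1}, \eqref{eq-E2} and \eqref{eq-E3} by their displayed prefactors. This defines a continuous map $E_\eta$ from $\mathcal B$ to a real vector space of the same dimension $\dim_\R\K+6N$. As $\eta\to0$, it converges uniformly to the smooth map $E_0$ with the components
\[
\ell,\qquad\Im r_j,\qquad\Re\big(r_j+\textstyle\sum_lr_l\big)-N-1,\qquad\bar\zeta_j-\xi_j,\qquad r_jV_j+\overline{r_jU_j}.
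\]
The first four groups are affine and independent. They vanish exactly for $\ell=0$, $r_j=1$ and $\zeta=\bar\xi$. On this affine subspace, by \eqref{eq-kappa}, the conjugate of the last component is
\[
U_j+\bar V_j=-2i\Big(\xi_j-\sum_{l\neq j}\frac1{\xi_j-\xi_l}\Big).
\]
It vanishes at $\xi=h$ by \eqref{eq-hermite}. The complex Jacobian of the bracket at $\xi=h$ is the matrix of the positive definite form
\[
\sum_j|X_j|^2+\sum_{j<l}\frac{|X_j-X_l|^2}{(h_j-h_l)^2}.
\]
So $Z_0$ is a non-degenerate zero of $E_0$, and we may assume that it is the only zero in $\mathcal B$. For all small $\eta$, the Brouwer degree of $E_\eta$ on $\mathcal B$ at $0$ is then $\pm1$. Hence $E_\eta$ has a zero, which we now fix.

The pair $s$ has no zeros on $\Sigma$. Indeed, $|\rho_l|\leq|x-x_l|$ outside the disks. So \eqref{eq-s} gives $s_1=s^0_1+O(\eta)\neq0$ for $|x|\leq2r_0$, and $s_2=s_2^0+O(\eta)\neq0$ for $|y|\leq2r_0$. The antipodal regions are covered by symmetry. On the rest of the sphere $s$, with its poles and residues, converges to the admissible pair $s^0$. Since \eqref{eq-E1} vanishes, $s$ is admissible.

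In particular $\omega_s$ has no periods around the poles. The loops $\partial D_j$, $b_j$ and their $\mu$--images generate $H_1(\Sigma,\mathbb Z)$, and $\omega_s$ is $\mu$--invariant. So all periods vanish, and $f=\int\omega_s$ is a complete minimal immersion with planar ends. In case (S) it has genus $N$ and four ends. In case (P) it descends to $\Sigma/\mu$, where it has three ends.

Finally, $\hat D_1\setminus\overline{D_1}$ is a homotopically non-trivial annulus in $\Sigma$ whose modulus tends to infinity as $\eta\to0$. Hence infinitely many conformal types occur. \qed

\end{document}
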